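# A (1 + ln 2 + ε)-Approximation for Steiner Forest

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$ we give a deterministic polynomial-time $(1+\ln 2+\varepsilon)$-approximation algorithm for Steiner Forest. In particular, the problem can be approximated within $1.694$. The best previous ratio was $1.994$, due to Gupta and Traub.

## 1. Introduction

In the Steiner Forest problem we are given an undirected graph with nonnegative rational edge costs and a set of vertex pairs, called *demands*. The goal is a cheapest edge set that connects the two ends of every demand.

### Previous results

| Ratio | Method | Reference |
|---|---|---|
| $2$ | primal-dual moat growing | Agrawal, Klein, Ravi [1]; Goemans, Williamson [6] |
| $96$ | greedy | Gupta, Kumar [8] |
| $69+\varepsilon$ | local search | Groß et al. [7] |
| $2-10^{-11}$ | moat growing, local search, autarkic pairs | Ahmadi et al. [2] |
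| $1.994$ | moat growing, relative greedy, autarkic triples | Gupta, Traub [10] |

To our knowledge, $1.994$ is the best ratio known. For the special case of Steiner Tree, Zelikovsky's relative greedy algorithm achieves $1+\ln 2+\varepsilon$ [12], and Byrka et al. achieve $\ln 4+\varepsilon$ [4].

### Our result

**Theorem 1.** For every fixed $\varepsilon>0$ there is a deterministic polynomial-time $(1+\ln 2+\varepsilon)$-approximation algorithm for Steiner Forest.

The exponent of the running time depends on $\varepsilon$ and is large. The algorithm is recursive rather than a local search. It improves the approximation guarantee of [7], but does not bound the locality gap of their neighborhood.

### Overview and credit

In one step we produce a constant number of smaller instances, each with a constant fraction fewer terminals. Passing to a smaller instance has a price. For at least one of them, the price is at most $1+\ln2+\varepsilon$ times the decrease of the optimum. We cannot tell which one, so we recurse on all of them. The depth is logarithmic, so the recursion tree has polynomial size.

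A step uses only one time window of the moat-growing algorithm, at whose end few moats are still active. The main structural result, Lemma 6, compares this window with an optimal forest. We set aside part of the forest for later steps. The remainder splits into small trees that separate no demand, together with a negligible number of other trees of bounded size. The two kinds of trees are exploited by two covering problems.

We use the following ideas from earlier work.

- Moat growing and its degree-counting analysis are from [1, 6].
- Moat growing with prescribed activity times is from [9, 11] and was also used in [2]. Gupta and Traub [10] combined it with the contraction of components in the style of [12]. Lemma 3 is a truncated variant of their argument.
- Buying sets that separate no demand, and charging them to moats that the optimum crosses once, follows the autarkic pairs and triples of [2, 10]. Recursing after such a step follows [3].
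- The proof of Lemma 6 uses exchanges modeled on the path/set swaps and compatible edges of [7].

Apart from textbook facts, we use only that a minimum Steiner tree on a constant number of terminals can be computed in polynomial time [5].

## 2. Preliminaries

An instance is $I=(G,c,D)$, where $G=(V,E)$ may have parallel edges and $D$ is the set of demands. We assume that $I$ is feasible and that all costs are positive, since edges of cost zero can be contracted at the outset. The ends of demands are the *terminals*. Their number is $n(I)$, and the optimal cost is $\mathrm{opt}(I)$.

A vertex set *separates* a demand if it contains exactly one of its ends. It is *closed* if it separates no demand. A union of closed sets is closed. We write $\delta_F(U)$ for the edges of $F$ with exactly one end in $U$. For a terminal set $X$, let $\mathrm{st}(X)$ be the minimum cost of a tree containing $X$. We only consider sets $X$ for which such a tree exists.

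**Constants.** Fix a rational $\lambda$ with $\ln 2<\lambda\le 0.7$, and fix $\eta\in(0,1/2]$ with $1/\eta$ an integer. Put
$$\alpha=1+\lambda,\qquad M=\eta^{-2/\eta},\qquad k=M/\eta,\qquad L=\eta^{-2},\qquad N=\eta^{-3},\qquad \gamma=\eta^2/M .$$

**Reductions.** A *reduction* of $I$ consists of an instance $I'$, a *price* $\pi$, and a polynomial-time lifting procedure. The procedure turns any solution of $I'$ of cost $C$ into a solution of $I$ of cost at most $C+\pi$. Reductions compose, and their prices add.

Theorem 1 will follow from the next statement.

**Theorem 2.** Given an instance $I$ with at least one demand, we can compute in polynomial time at most $N+1$ reductions $(I',\pi)$ of $I$. Each has $n(I')\le(1-\gamma)\,n(I)$, and at least one satisfies
$$\pi\le(\alpha+240\eta)\,\bigl(\mathrm{opt}(I)-\mathrm{opt}(I')\bigr).$$

### Moat growing

A *run* maintains a partition of $V$ into *clusters*, initially singletons, and radii $r_v(t)$, initially zero. At each time some clusters are *active*, and the radii of their vertices grow at unit rate.

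Whenever an edge $e=uv$ between different clusters has $r_u+r_v=c_e$, we *record* $e$ and merge the two clusters. Ties are processed one edge at a time. The clusters "at time $t$" are those after all merges at time $t$. Thus an edge $e=uv$ between different clusters at time $t$ has $r_u(t)+r_v(t)<c_e$. The recorded edges form a forest that contains a spanning tree of every cluster.

Stop a run at time $\theta$, and let $y_U$ be the length of time for which $U$ was an active cluster. The sets with $y_U>0$ are the *moats*. Define
$$\mathrm{load}(e)=\sum_{U:\,e\in\delta_E(U)}y_U .$$
Then $\mathrm{load}(e)\le c_e$, with equality for recorded edges. If $e=uv$ joins different clusters at time $\theta$, then $\mathrm{load}(e)=r_u(\theta)+r_v(\theta)$. The *slack* of $e$ is $s(e)=c_e-\mathrm{load}(e)$.

In the *standard run*, a cluster is active exactly when it is not closed. The instance $I^\theta$ is obtained by contracting the clusters of the standard run at time $\theta$, deleting loops and trivial demands, and using the slacks as costs. It has the following properties.

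- Its costs are positive, and its terminals are the active clusters at time $\theta$.
- It satisfies $\mathrm{opt}(I^\theta)\le\mathrm{opt}(I)$.
- Its standard run is the continuation of the standard run on $I$.

## 3. Two reductions

**Purchase.** Let $\mathcal K$ be a family of closed sets of terminals. Let $I-\mathcal K$ be the instance obtained by deleting every demand contained in a member of $\mathcal K$. This is a reduction of price $\sum_{X\in\mathcal K}\mathrm{st}(X)$, where lifting adds a minimum tree for each $X$. Since the members of $\mathcal K$ are closed, no vertex of $\bigcup\mathcal K$ remains a terminal.

**Growth.** The second reduction passes to $I^\theta$. It can buy some trees to avoid paying for the moats they meet.

**Lemma 3.** Let $y$ come from the standard run on $I$ stopped at $\theta$, and let $\mathcal X$ be a possibly empty family of terminal sets of size at most $2k$. Then $I^\theta$ is a reduction of $I$ with price
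$$\sum_{X\in\mathcal X}\bigl(\mathrm{st}(X)+2\theta\bigr)+2\sum_{U:\;U\cap\bigcup\mathcal X=\emptyset}y_U .$$

*Proof.* Let $B$ be the union of minimum trees for the sets in $\mathcal X$. Let $c'$ be zero on $B$ and equal to $c$ elsewhere. Perform a second run up to time $\theta$ with costs $c'$. In this run, a cluster is active at time $t$ if it meets a cluster that is active at time $t$ in the standard run. Primes refer to the second run.

By construction $r'_v(t)\ge r_v(t)$ for all $v$ and $t$. An edge $e=uv$ recorded in the standard run by time $t$ therefore has $r'_u(t)+r'_v(t)\ge c_e\ge c'_e$. So its ends lie in one cluster of the second run. Hence every cluster of the second run at time $t$ is a union of standard clusters at time $t$. In particular, its inactive clusters are closed.

Each $X\in\mathcal X$ lies in a single cluster of the second run from time $0$ on. So at any time at most $|\mathcal X|$ clusters meet $\bigcup\mathcal X$. Every other active cluster contains an active standard cluster disjoint from $\bigcup\mathcal X$. Integrating over time gives
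$$\sum_U y'_U\le\theta|\mathcal X|+\sum_{U:\;U\cap\bigcup\mathcal X=\emptyset}y_U. \tag{1}$$

Now let $R$ be a solution of $I^\theta$, and let $Z$ be the forest recorded in the second run. Then $Z\cup R$ is feasible for $I$. Extend $Z$ to a maximal forest in $Z\cup R$, and let $Q$ be the union of the demand paths in this forest.

If $e\in Q\cap Z$, then $c'_e=\mathrm{load}'(e)$. If $e=uv\in Q\setminus Z$, then $e\in R$ and $e$ joins different final clusters in both runs. In that case
$$c'_e\le c_e=s(e)+r_u(\theta)+r_v(\theta)\le s(e)+\mathrm{load}'(e).$$
Consequently
$$c(Q)\le c(B)+c'(Q)\le c(B)+s(R)+\sum_U y'_U\,|\delta_Q(U)|. \tag{2}$$

Fix a time $t$ and contract the clusters of the second run at that time. This turns $Q$ into a forest, because $Z\cup Q$ is a forest in which every cluster is connected. Discard the isolated nodes. No closed cluster has degree one, since every edge of $Q$ lies on a demand path. So inactive clusters have degree at least two, and the degrees of the active clusters sum to at most twice their number.

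Integrating over time, the last sum in (2) is at most $2\sum_U y'_U$. Together with (1), this proves the lemma. ∎

## 4. Choosing a time window

**Lemma 4.** Let $I$ have at least one demand. In polynomial time we can find $\sigma,\theta>0$ with the following properties. Put $\tilde I=I^\sigma$, $\tilde n=n(\tilde I)$ and $m=n(\tilde I^{\theta})$. Let $Y=\sum_U y_U$ for the standard run on $\tilde I$ stopped at $\theta$. Then:

1. $\tilde I$ is a reduction of $I$ with price $\pi_*\le4\eta^2Y$;
2. $m\theta\le2\eta Y$ and $\tilde n\theta\le MY$;
3. $\tilde n\le n(I)$ and $m\le\eta\,n(I)$.

*Proof.* Let $\nu(t)$ be the number of active clusters at time $t$ in the standard run on $I$, and let $\Phi(t)=\int_0^t\nu$. The function $\nu$ is a right-continuous step function. It equals $n(I)$ near $0$ and is eventually $0$. It is nonincreasing, because unions of closed sets are closed.

The function $t\nu(t)-\eta\Phi(t)$ is positive for small $t>0$, nondecreasing between consecutive merge times, and eventually negative. So there is a first $\tau>0$ with $\tau\nu(\tau)\le\eta\Phi(\tau)$, and $\tau$ is a merge time. Put $\sigma=\tau/M$ and $\theta=\tau-\sigma$.

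On $(0,\tau)$ we have $\nu(t)>\eta\Phi(t)/t$, so $\Phi(t)\,t^{-\eta}$ is increasing there. Hence
$$\Phi(\sigma)\le M^{-\eta}\Phi(\tau)=\eta^2\Phi(\tau).$$
Since $Y=\Phi(\tau)-\Phi(\sigma)$, this gives $\Phi(\tau)\le2Y$ and $\Phi(\sigma)\le2\eta^2Y$.

Lemma 3 with $\mathcal X=\emptyset$ gives property 1, with $\pi_*=2\Phi(\sigma)$. For property 2,
$$m\theta\le\tau\nu(\tau)\le2\eta Y,\qquad \tilde n\theta\le M\sigma\nu(\sigma)\le M\Phi(\sigma)\le MY.$$
For property 3, we have $\tilde n=\nu(\sigma)\le n(I)$ and $m\le\eta\Phi(\tau)/\tau\le\eta\,n(I)$. ∎

## 5. A covering lemma

Consider an explicitly given ground set whose elements $U$ have weights $y_U\ge0$ of total $Y$. We are also given a list of *candidates*. Each candidate $X$ has a cost $\kappa(X)\ge0$ and covers some of the elements. For a family $\mathcal O$ of candidates, let $\kappa(\mathcal O)$ be its total cost, and let $\mathrm{cov}(\mathcal O)$ be the total weight of the elements it covers.

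**Lemma 5.** The following can be computed deterministically in polynomial time.

**(a)** A family $\mathcal X$ such that, for every family $\mathcal O$,
$$\kappa(\mathcal X)-2\,\mathrm{cov}(\mathcal X)\le\lambda\,\kappa(\mathcal O)-\mathrm{cov}(\mathcal O).$$

**(b)** Families $\mathcal K_1,\dots,\mathcal K_N$ such that, for every family $\mathcal O$,
$$\frac1L\sum_{i=1}^N\kappa(\mathcal K_i)-\alpha\sum_U y_U\min\Bigl\{1,\frac{\mu_U}{L}\Bigr\}\le\kappa(\mathcal O)-\alpha\,\mathrm{cov}(\mathcal O)+3\eta Y,$$
where $\mu_U$ is the number of indices $i$ for which $\mathcal K_i$ covers $U$.

*Proof.* For $\beta>0$ consider the linear program
$$\min\ \sum_X\kappa(X)x_X-\beta\sum_U y_Uz_U\quad\text{subject to}\quad z_U\le\sum_{X\text{ covers }U}x_X,\qquad 0\le x,z\le1.$$
Its value is at most $\kappa(\mathcal O)-\beta\,\mathrm{cov}(\mathcal O)$ for every $\mathcal O$.

(a) Solve the program for $\beta=1/\lambda$. Put each $X$ into $\mathcal X$ independently with probability $\lambda x_X$. Element $U$ is covered with probability at least
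$$1-e^{-\lambda z_U}\ge1-2^{-z_U}\ge z_U/2,$$
where the last step is concavity on $[0,1]$. So the expectation of the left side of (a) is at most $\lambda$ times the value of the program.

(b) Solve the program for $\beta=\alpha$. Put each $X$ into each $\mathcal K_i$ independently with probability $\eta x_X$. Since $N\eta=L$, the expectation of $\frac1L\sum_i\kappa(\mathcal K_i)$ is $\sum_X\kappa(X)x_X$.

The variable $\mu_U$ stochastically dominates a binomial variable $\xi$ with $N$ trials and success probability $1-e^{-\eta z_U}$. We have $L(z_U-\eta/2)\le\mathbb E\xi\le L$ and $\operatorname{Var}\xi\le L$. Therefore
$$\mathbb E\min\{L,\mu_U\}\ge\mathbb E\xi-\mathbb E|\xi-\mathbb E\xi|\ge L(z_U-\eta/2)-\sqrt L=L(z_U-3\eta/2).$$
As $\alpha\le2$, the expectation of the left side of (b) is at most the value of the program plus $3\eta Y$.

Neither left side depends on $\mathcal O$. After any subset of the random choices has been fixed, its expectation can be computed exactly in polynomial time. In (b) this uses that each $\mu_U$ remains a sum of $N$ independent Bernoulli variables. The method of conditional expectations completes the proof. ∎

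## 6. The algorithm for Theorem 2

1. **Window.** Compute $\tilde I$, $\theta$ and $\pi_*$ by Lemma 4. In both applications of Lemma 5 below, the ground set consists of the moats of the standard run on $\tilde I$ stopped at $\theta$, with weights $y_U$.

2. **Growth option.** The candidates are the nonempty sets $X$ of at most $2k$ terminals of $\tilde I$. Candidate $X$ costs $\mathrm{st}(X)+2\theta$ and covers the moats that it meets. Obtain $\mathcal X$ from Lemma 5(a), and put
$$\pi_0=\kappa(\mathcal X)+2Y-2\,\mathrm{cov}(\mathcal X).$$
Output $(\tilde I^\theta,\ \pi_*+\pi_0)$.

3. **Purchase options.** The candidates are the nonempty closed sets $X$ of at most $k$ terminals of $\tilde I$. Candidate $X$ costs $\mathrm{st}(X)$. It covers a moat $U$ if it contains both ends of every demand separated by $U$. Obtain $\mathcal K_1,\dots,\mathcal K_N$ from Lemma 5(b), and put $\pi_i=\kappa(\mathcal K_i)$. For each $i$ with $|\bigcup\mathcal K_i|\ge\gamma\tilde n$, output $(\tilde I-\mathcal K_i,\ \pi_*+\pi_i)$.

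There are at most $2|V|$ moats and polynomially many candidates, so this takes polynomial time. By Section 3 and Lemma 4, every output is a reduction of $I$ with at most $(1-\gamma)n(I)$ terminals. It remains to show that one output has a small enough price.

**Notation for Sections 7 and 8.** Vertices, costs, demands, moats and slacks now refer to $\tilde I$ and its standard run stopped at $\theta$. Fix an optimal solution $F$ of $\tilde I$. It is a forest, and the *path* of a demand means its path in $F$. Put
$$\deg(U)=|\delta_F(U)|,\qquad \Delta=\mathrm{opt}(\tilde I)-\mathrm{opt}(\tilde I^\theta).$$
Every moat separates a demand, so $\deg(U)\ge1$.

## 7. The structure of an optimal forest

The slack of $F$ can be far larger than $\Delta$, because $F$ also serves demands that remain unconnected at time $\theta$. The next lemma removes this excess slack while disconnecting little.

**Lemma 6.** There are a set $S\subseteq F$ and a number $u\ge0$ such that:

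1. $\Delta\ge\sum_U y_U\deg(U)+u$;
2. $s(F\setminus S)\le2.4\,u$;
3. no edge of $S$ has both ends in one moat;
4. at most $80m$ components of $(V,F\setminus S)$ are not closed.

*Proof.* Let $H$ be the multigraph whose vertices are the clusters at time $\theta$ and whose edges are the edges of $F$ between different clusters. Its edges have the positive lengths $s$. Let $A$ be the set of the $m$ active clusters.

Let $J\subseteq E(H)$ be a shortest edge set that connects every two vertices of $A$ that are connected in $H$. Put $u=s(F\setminus J)$. Since $J$ is feasible for $\tilde I^\theta$,
$$\Delta\ge c(F)-s(J)=\sum_U y_U\deg(U)+u.$$
This is property 1. We will choose $S\subseteq J$. That gives property 3, because every moat lies inside a cluster at time $\theta$. If $J=\emptyset$, then $S=\emptyset$ works, so assume $J\neq\emptyset$.

**Key paths.** By minimality, $J$ is a forest with all leaves in $A$. A component of $H$ that meets $V(J)$ contains exactly one tree of $J$, and this tree contains all vertices of $A$ in that component.

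Call a vertex of $J$ a *key vertex* if it lies in $A$ or has degree at least three in $J$. There are at most $2m$ key vertices. They divide $J$ into at most $2m$ *key paths*, whose inner vertices have degree two in $J$ and are not in $A$.

We use the following exchange property.

> **(E)** Let $Q$ be a walk in $H$ between $p,p'\in V(J)$. If $P'$ is a subpath both of a key path and of the $p$–$p'$ path in $J$, then $s(P')\le s(Q)$.

Indeed, deleting the edges and inner vertices of $P'$ splits its tree into two parts and removes no vertex of $A$. The walk $Q$ reconnects the two parts, so (E) follows from the minimality of $J$.

**Cells.** In the components of $H$ that meet $V(J)$, let $h(x)$ be the distance from $x$ to $V(J)$. Fix a shortest-path forest with root set $V(J)$. The *cell* of $p\in V(J)$ is the vertex set of the tree rooted at $p$. It contains no other vertex of $J$, and its tree uses no edge of $J$.

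For a key path $P$ define:

- $W_P$, the union of the cells of the inner vertices of $P$;
- $H_P$, the subgraph of $H$ induced by $W_P$;
- $E_P$, the set of edges of $E(H)\setminus J$ with at least one end in $W_P$;
- $b_P=s(E_P)/10$.

The sets $W_P$ are pairwise disjoint. Hence
$$\sum_P s\bigl(E(H_P)\setminus J\bigr)\le u,\qquad\sum_P s(E_P)\le2u. \tag{3}$$

Call an edge of $P$ *cyclic* if it lies on a cycle of $H_P$, where two parallel edges count as a cycle. Call it *peripheral* if it lies in an initial or final subpath of $P$ of length at most $b_P$. Define $S$ to be the set of edges of $J$ that are neither cyclic nor peripheral.

**Proof of property 2.** By (3), the peripheral edges have total length at most $\sum_P2b_P\le0.4\,u$.

Now consider a key path $P$ that has a cyclic edge. Let $P^\circ$ be its subpath from the first inner vertex $p$ to the last inner vertex $p'$. The edges of $J$ in $H_P$ are exactly those of $P^\circ$.

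Duplicate in $H_P$ the non-cyclic edges of $P^\circ$. Then no single edge separates $p$ from $p'$, so by Menger's theorem there are two edge-disjoint $p$–$p'$ paths. By (E), each has length at least $s(P^\circ)$. Thus
$$2s(P^\circ)\le s(P^\circ)+s(\text{non-cyclic edges of }P^\circ)+s\bigl(E(H_P)\setminus J\bigr).$$
So the cyclic edges of $P$ have length at most $s(E(H_P)\setminus J)$. By (3), all cyclic edges together have length at most $u$. Adding $s(F\setminus J)=u$ gives $s(F\setminus S)\le2.4\,u$.

**Exits.** Fix a key path $P$. For an inner vertex $p$, let $\rho(p)$ be the distance along $P$ from $p$ to the nearer end of $P$. Call $p$ an *exit* if some edge $f=xx'\in E(H)\setminus J$ has $x$ in the cell of $p$ and $x'\notin W_P$.

In that case $x'$ lies in the cell of a vertex $p'$ that is not an inner vertex of $P$. The $p$–$p'$ path in $J$ therefore contains the part of $P$ from $p$ to one of its ends. By (E) and the inequality $h(x')\le h(x)+s(f)$,
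$$\rho(p)\le h(x)+s(f)+h(x')\le2\bigl(h(x)+s(f)\bigr).$$

Choose one such edge $f$ for each exit $p$. The tree path from $p$ to $x$, together with $f$, is a subset of $E_P$ of length $h(x)+s(f)$. These subsets are disjoint for different exits of $P$. Therefore
$$\sum_{p\text{ exit of }P}\rho(p)\le2s(E_P)=20\,b_P .$$
So at most $19$ exits have $\rho(p)>b_P$. Cut $P$ at these exits into at most $20$ *sections*. Over all key paths there are at most $40m$ sections.

**Claim.** If $e,e'\in S$ lie in the same section, then every demand path contains both or neither.

To prove the claim, assume $e\ne e'$. Let $p_1,\dots,p_j$ be the vertices between $e$ and $e'$ on their key path $P$, and let $W$ be the union of their cells. Since $e$ and $e'$ are not peripheral, every $p_i$ has $\rho(p_i)>b_P$. Since $P$ was not cut at $p_i$, no $p_i$ is an exit.

So an edge outside $J$ that leaves $W$ must end in the cell of another inner vertex of $P$. Together with the two tree paths and a subpath of $P$, it would form a cycle of $H_P$ through $e$ or $e'$. This is impossible because $e$ and $e'$ are not cyclic. Hence $e$ and $e'$ are the only edges of $H$ that leave $W$.

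The set $W$ contains no vertex of $A$, since the vertices of $A$ in this component of $H$ are key vertices. Viewed as a subset of $V$, the set $W$ is therefore a union of closed clusters. It is thus closed, and $\delta_F(W)=\{e,e'\}$. Every demand path crosses a closed set an even number of times, which proves the claim.

**Proof of property 4.** For a demand $d$, let $\chi_d\in\mathbb F_2^S$ indicate the edges of $S$ on its path. By the claim, these vectors span a space of dimension at most $40m$.

Form a graph $\Gamma$ on the components of $(V,F\setminus S)$, with one edge for each demand whose ends lie in different components. Consider the linear map that sends each edge of $S$ to the sum of the unit vectors of the two components it joins. It sends $\chi_d$ to the sum of the unit vectors of the components containing the ends of $d$.

For the demands in a spanning forest of $\Gamma$, these images are linearly independent. So this forest has at most $40m$ edges, and $\Gamma$ has at most $80m$ non-isolated vertices. These vertices are exactly the components that are not closed. ∎

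### Two reference families

A *block* is a component of $(V,F\setminus S)$ that contains a terminal. A block is *small* if it is closed and has at most $k$ terminals. All other blocks are called *large*. By Lemma 6, there are at most $80m+\tilde n/k$ large blocks. Let $F_{\rm sm}$ and $F_{\rm lg}$ be the edge sets of the small and the large blocks.

The terminal sets of the small blocks form a family $\mathcal O_{\rm sm}$ of purchase candidates, with
$$\kappa(\mathcal O_{\rm sm})\le c(F_{\rm sm}). \tag{4}$$

We divide the terminals of each large block into groups. Root the block, and repeat the following while at least $k$ of its terminals are unassigned.

1. Take a lowest vertex $v$ whose subtree contains at least $k$ unassigned terminals.
2. Collect the child subtrees of $v$ with their edges to $v$, one at a time, and finally $v$ itself. Stop as soon as at least $k$ unassigned terminals have been collected. There are then fewer than $2k$.
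3. Make these terminals a group. Remove the collected subtrees and edges, but keep $v$.

Any terminals left at the end form one last group.

The groups are spanned by edge-disjoint subtrees of $F_{\rm lg}$. All but at most one group per block have at least $k$ terminals, so there are at most $80m+2\tilde n/k$ groups. They form a family $\mathcal O_{\rm lg}$ of growth candidates. By Lemma 4 and $k=M/\eta$,
$$\kappa(\mathcal O_{\rm lg})\le c(F_{\rm lg})+2\theta\,(80m+2\tilde n/k)\le c(F_{\rm lg})+324\,\eta Y. \tag{5}$$

## 8. Proof of Theorem 2

We call a moat $U$:

- *hit* if it contains a terminal of a large block, that is, if $\mathcal O_{\rm lg}$ covers it;
- *resolved* if a single small block contains all demands that it separates, that is, if $\mathcal O_{\rm sm}$ covers it;
- *private* if there is an edge $e_U\in\delta_F(U)$ such that $U$ separates every demand whose path contains $e_U$.

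A moat may have several of these properties. Fix one edge $e_U$ for each private moat. We write $y(\text{hit})$ for the total weight of the hit moats, and similarly for the other properties.

### What a purchase saves

For $1\le i\le N$, let $g_i$ be the total weight of the private moats covered by $\mathcal K_i$. Delete from $F$ the edges $e_U$ of these moats. A demand whose path uses such an edge is separated by $U$, so it is absent from $\tilde I-\mathcal K_i$. The remaining edges are therefore feasible for $\tilde I-\mathcal K_i$.

Each deleted edge $e$ costs at least $\mathrm{load}(e)\ge\sum_{U:\,e_U=e}y_U$. Hence
$$\mathrm{opt}(\tilde I)-\mathrm{opt}(\tilde I-\mathcal K_i)\ge g_i. \tag{6}$$

Every moat covered by $\mathcal K_i$ meets $\bigcup\mathcal K_i$, and the moats active at one time are disjoint. So we also have
$$g_i\le\theta\,\Bigl|\bigcup\mathcal K_i\Bigr|. \tag{7}$$

### Averaging the options

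**Lemma 7.**
$$\pi_0+\frac1{2L}\sum_{i=1}^N(\pi_i-\alpha g_i)\le\alpha\Delta+230\,\eta Y.$$

*Proof.* Apply Lemma 5(a) with $\mathcal O=\mathcal O_{\rm lg}$. By (5) and $\lambda\le0.7$,
$$\pi_0\le\lambda\,c(F_{\rm lg})+2Y-y(\text{hit})+227\,\eta Y. \tag{8}$$

Next, $\sum_i g_i=\sum_{U\text{ private}}y_U\mu_U$. Therefore
$$\sum_U y_U\min\{1,\mu_U/L\}\le\frac1L\sum_i g_i+Y-y(\text{private}).$$
Apply Lemma 5(b) with $\mathcal O=\mathcal O_{\rm sm}$. By (4) and the last inequality,
$$\frac1L\sum_i(\pi_i-\alpha g_i)\le c(F_{\rm sm})+\alpha\bigl(Y-y(\text{private})-y(\text{resolved})\bigr)+3\eta Y. \tag{9}$$

Add (8) and one half of (9), and split each edge cost into load and slack. Since $1/2\le\lambda$, the left side of the lemma is at most
$$\sum_U y_U\,q(U)+\lambda\,s(F\setminus S)+230\,\eta Y, \tag{10}$$
where, with brackets denoting indicators for $U$,
$$q(U)=\lambda\,|\delta_{F_{\rm lg}}(U)|+\tfrac12|\delta_{F_{\rm sm}}(U)|+2-[\text{hit}]+\tfrac\alpha2\bigl(1-[\text{private}]-[\text{resolved}]\bigr).$$

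We show that $q(U)\le\alpha\deg(U)$ for every moat $U$. The first two terms of $q(U)$ sum to at most $\lambda\deg(U)$. We also use the following observation.

> **(O)** If $U$ is not hit, then every demand separated by $U$ has both ends in one small block, and that block contains an edge of $\delta_F(U)$.

Indeed, the end of the demand in $U$ must lie in a small block, and small blocks are closed and connected.

**Case $\deg(U)=1$.** A demand path that uses the single edge of $\delta_F(U)$ has exactly one end in $U$. So $U$ is private.

If $U$ is hit, then $q(U)\le\lambda+1=\alpha$. Otherwise, by (O), the single edge belongs to a small block, and this block contains all demands separated by $U$. So $U$ is resolved, and
$$q(U)=\tfrac12+2-\tfrac\alpha2\le\alpha,$$
because $\alpha>5/3$.

**Case $\deg(U)=2$.** If $U$ is hit, resolved or private, then $q(U)\le2\lambda+2=2\alpha$, since $\alpha/2\le1$. It remains to show that if $U$ is neither hit nor resolved, then it is private.

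In that situation, (O) gives $\delta_F(U)=\{e,e'\}$, where $e$ and $e'$ belong to different small blocks $T$ and $T'$. Suppose that a demand path contains both edges. The part of the path between them lies entirely inside $U$ or entirely outside $U$. By property 3 of Lemma 6, edges inside $U$ are not in $S$.

- If the middle part lies inside $U$, it connects $T$ to $T'$ in $F\setminus S$. This contradicts $T\ne T'$.
- If it lies outside $U$, the two outer parts of the path lie inside $U$. The demand then has one end in $T$ and the other in $T'$. This contradicts that $T$ is closed.

So every demand path containing $e$ crosses $\delta_F(U)$ exactly once, and $U$ is private.

**Case $\deg(U)\ge3$.** Here
$$q(U)\le\lambda\deg(U)+2+\tfrac\alpha2\le\lambda\deg(U)+3\le\alpha\deg(U).$$

This proves $q(U)\le\alpha\deg(U)$ in all cases. Moreover, $2.4\lambda\le1+\lambda=\alpha$ because $\lambda\le0.7$. By properties 1 and 2 of Lemma 6, expression (10) is at most
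$$\alpha\sum_U y_U\deg(U)+\alpha u+230\,\eta Y\le\alpha\Delta+230\,\eta Y.\qquad∎$$

### Conclusion

Suppose first that some purchase option that was output satisfies $\pi_*+\pi_i\le\alpha g_i$. By (6) and $\mathrm{opt}(\tilde I)\le\mathrm{opt}(I)$, this option satisfies the inequality of Theorem 2.

Suppose now that there is no such option. We claim that $\pi_i-\alpha g_i\ge-4\eta^2Y$ for every $1\le i\le N$.

- If option $i$ was output, then $\pi_i-\alpha g_i>-\pi_*\ge-4\eta^2Y$.
- If it was not output, then (7) and Lemma 4 give $g_i\le\gamma\tilde n\theta\le\gamma MY=\eta^2Y$. The claim follows from $\pi_i\ge0$ and $\alpha\le2$.

Since $N/L=1/\eta$, Lemma 7 now gives
$$\pi_*+\pi_0\le4\eta^2Y+\alpha\Delta+230\,\eta Y+2\eta Y\le\alpha\Delta+240\,\eta Y.$$
Property 1 of Lemma 6 and $\deg(U)\ge1$ imply $Y\le\Delta$. Also $\Delta\le\mathrm{opt}(I)-\mathrm{opt}(\tilde I^\theta)$. So the growth option satisfies the inequality of Theorem 2. ∎

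## 9. Proof of Theorem 1

Choose $\lambda$ and $\eta$ so that $\alpha^*:=\alpha+240\eta\le1+\ln2+\varepsilon$.

**Algorithm.** If $I$ has no demands, return the empty set. Otherwise compute the reductions of Theorem 2, solve each reduced instance recursively, lift the solutions, and return the cheapest.

**Approximation ratio.** We use induction on $n(I)$. Let $(I',\pi)$ be a reduction that satisfies the inequality of Theorem 2. Its lifted solution costs at most
$$\pi+\alpha^*\,\mathrm{opt}(I')\le\alpha^*\,\mathrm{opt}(I).$$

**Number of calls.** Each call makes at most $N+1$ recursive calls, and the depth is at most $1+\gamma^{-1}\ln n(I)$. So there are $n(I)^{O(\gamma^{-1}\log N)}$ calls, which is polynomial for fixed $\varepsilon$. The graphs never grow.

**Size of the numbers.** Suppose that all costs in a call are multiples of $1/K$ for an integer $K$. The time to the next merge is a current slack divided by $1$ or $2$. So all merge times of the standard run, and all radii at those times, are multiples of $1/(2^{|V|}K)$.

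Consequently $\sigma$, $\theta$ and all costs of the reduced instances are multiples of $1/(2^{|V|}MK)$. Costs never increase, so bit lengths grow by $O(|V|)$ per level of the recursion. The same argument bounds the numbers in the second run of Lemma 3. Hence the total running time is polynomial in the input size. ∎

## References

[1] A. Agrawal, P. Klein, R. Ravi. When trees collide: An approximation algorithm for the generalized Steiner problem on networks. *SIAM J. Comput.* 24, 1995.

[2] A. Ahmadi, I. Gholami, M. Hajiaghayi, P. Jabbarzade, M. Mahdavi. Breaking a long-standing barrier: 2−ε approximation for Steiner Forest. *FOCS* 2025. arXiv:2504.11398.

[3] A. Ahmadi, I. Gholami, M. Hajiaghayi, P. Jabbarzade, M. Mahdavi. 2-approximation for prize-collecting Steiner forest. *SODA* 2024.

[4] J. Byrka, F. Grandoni, T. Rothvoß, L. Sanità. Steiner tree approximation via iterative randomized rounding. *J. ACM* 60, 2013.

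[5] S. E. Dreyfus, R. A. Wagner. The Steiner problem in graphs. *Networks* 1, 1971.

[6] M. X. Goemans, D. P. Williamson. A general approximation technique for constrained forest problems. *SIAM J. Comput.* 24, 1995.

[7] M. Groß, A. Gupta, A. Kumar, J. Matuschke, D. R. Schmidt, M. Schmidt, J. Verschae. A local-search algorithm for Steiner Forest. *ITCS* 2018. arXiv:1707.02753.

[8] A. Gupta, A. Kumar. Greedy algorithms for Steiner Forest. *STOC* 2015. arXiv:1412.7693.

[9] A. Gupta, A. Kumar, M. Pál, T. Roughgarden. Approximation via cost-sharing: A simple approximation algorithm for the multicommodity rent-or-buy problem. *FOCS* 2003.

[10] A. Gupta, V. Traub. Steiner Forest: A simplified better-than-2 approximation. arXiv:2511.18460, 2025.

[11] J. Könemann, S. Leonardi, G. Schäfer. A group-strategyproof mechanism for Steiner forests. *SODA* 2005.

[12] A. Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical Report CS-96-06, University of Virginia, 1996.
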